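\documentclass[leqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{nota}[thm]{Notation}

\newcommand\PP{{\bf P}}
\newcommand\RR{{\bf R}}
\newcommand\OO{\mathcal{O}}
\newcommand\EE{\mathcal{E}}
\newcommand\HH{\mathbb{H}}
\newcommand\mm{\mathfrak{m}}
\newcommand\pp{\mathfrak{p}}
\newcommand\qq{\mathfrak{q}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\sExt{\mathcal{E}xt}
\newcommand\reg{\mathrm{reg}}
\newcommand\Vol{\mathrm{Vol}}

\title{The sharp effective Nullstellensatz in the presence of quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

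\begin{document}

\begin{abstract}
In this article we prove that Koll\'ar's bound in the effective Nullstellensatz remains valid when equations of degree two are allowed. In particular, over any field, any number of quadrics in $n\geq 2$ variables without common zero satisfy a B\'ezout identity of degree at most $2^n$. This value is optimal. The best previous estimate was $2^{n+1}-1$.

The proof has two steps. First, a product of forms vanishing on the Vogel cycles of the equations has zero class in the hypercohomology of their Koszul complex. Second, membership in the ideal is deduced from the vanishing of cohomology of the ambient space. In this way the B\'ezout number and the Macaulay bound enter the estimate only through their maximum.

In the last part, the same argument gives a sharp bound for membership in zero-dimensional ideals, removes the factor $2$ from Jelonek's bound on arithmetically Cohen-Macaulay and on smooth complex projective varieties, and provides estimates for unimodular matrices and sparse systems.
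\end{abstract}

\maketitle

\noindent{\footnotesize Math.\ Sub.\ Class.: 14Q20, 13P10, 13D02, 13D45, 14C17, 14M25.}
\medskip

\section{Introduction.}

Hilbert's Nullstellensatz is the basic link between systems of polynomial equations and ideals. It says that polynomials $f_1,\ldots,f_m\in k[x_1,\ldots,x_n]$ with no common zero over the algebraic closure $\bar k$ satisfy a B\'ezout identity
\begin{equation}\label{eqBezout}
1=q_1f_1+\cdots+q_mf_m .
\end{equation}
A bound on the degree $\max_i\deg(q_if_i)$ of this identity reduces the search for it to linear algebra. Such bounds are used in elimination theory, in complexity theory and in diophantine approximation (see the survey \cite{Te90}).

The first bound, due to Hermann \cite{He26}, is doubly exponential in $n$. Singly exponential bounds were found by Brownawell \cite{Br87} in characteristic zero, and by Caniglia, Galligo and Heintz \cite{CGH88} in general. Assume that $n\geq 2$ and that the degrees of the equations are $d_1\geq\cdots\geq d_m\geq 2$. (The case $n=1$ is elementary, and a linear equation eliminates a variable.) Set
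\begin{equation}\label{eqN}
N:=\begin{cases} d_1\cdots d_m & \text{if } m\leq n,\\ d_1\cdots d_{n-1}d_m & \text{if } m>n.\end{cases}
\end{equation}
In 1988 Koll\'ar \cite{Ko88} proved that there is an identity \eqref{eqBezout} of degree at most $N$, provided that the $d_i$ are different from $2$. This bound is optimal.

\medskip

The restriction on the degrees comes from the method, and the bound has been expected to hold without it (see the introduction of \cite{So99}). The excluded case is a central one, since any system becomes quadratic after adding variables. For quadrics, Koll\'ar's theorem gives $3^n$ in place of the expected $2^n$. Sabia and Solern\'o \cite{SS95} obtained $n2^{n+2}$. Sombra \cite{So99} then proved the bound $2N$ for all degrees. Finally Jelonek \cite{Je05} proved the bound $N$ when $m\leq n$, and the bound $2N-1$ when $m>n$. A factor $2$ thus remained for overdetermined systems.

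In this article we remove it, both in the B\'ezout identity and in the stronger homogeneous form of Koll\'ar's theorem.

\begin{thm}\label{ThmMain}
Let $k$ be a field, $n\geq 2$ and $d_1\geq\cdots\geq d_m\geq 2$.
\begin{enumerate}
\item If $J\subset k[x_0,\ldots,x_n]$ is generated by nonzero forms of degrees $d_1,\ldots,d_m$, then $(\sqrt J)^N\subseteq J$.
\item If $f_1,\ldots,f_m\in k[x_1,\ldots,x_n]$ have degrees $d_1,\ldots,d_m$ and no common zero in $\bar k^n$, then they satisfy \eqref{eqBezout} with $\deg(q_if_i)\leq N$ for all $i$.
\end{enumerate}
For every such $n$ and $d_1,\ldots,d_m$ with $m\geq 2$, neither statement holds with $N-1$ in place of $N$.
\end{thm}

A geometric version of the problem was introduced by Ein and Lazarsfeld \cite{EL99}. For sections of an ample line bundle $L$ on a smooth complex projective variety $X$ of dimension $n$, they obtain the exponent $n\deg_LX$ for the ideal sheaf and $(n+1)\deg_LX$ for global division, and they ask whether the factors $n$ and $n+1$ are needed. Very recently Li, Meng, Su and Zhu \cite{LMSZ} obtained the sharp exponent $\deg_LX$ on projective Cohen-Macaulay schemes. Their work, which also uses reduction along divisors and Koszul complexes, is the closest to ours, and we claim no novelty for those consequences of our results that only concern ideal sheaves. Theorem \ref{ThmMain} needs more than an inclusion of sheaves. Such an inclusion only places $(\sqrt J)^N$ in the saturation of $J$, and the remaining difficulty is at the irrelevant ideal.

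\medskip

We proceed in two steps. As in \cite{Ko88} and \cite{Br98}, we cut $\PP^n$ by at most $n$ combinations of the equations, discarding at each stage the components that lie in $V(J)$. The discarded cycles have total multiplicity at most $N$. We first show that a product of forms vanishing on these cycles has zero class in the hypercohomology of the Koszul complex. We then observe that a form with zero class lies in $J$ as soon as its degree reaches the Macaulay bound, which is $n+2$ for quadrics. The degree spent in the first step counts towards the second one, so the two costs are not added.

\begin{exmp}
Consider the ideals
\[
J_1=(x_1^2,\ x_1x_n-x_2^2,\ \ldots,\ x_{n-2}x_n-x_{n-1}^2,\ x_{n-1}x_n-x_0^2),\qquad J_2=(x_0^2,\ldots,x_n^2).
\]
For $J_1$ the discarded cycle is one point with multiplicity $2^n$, and $x_0^{2^n-1}\notin J_1$. For $J_2$ nothing is discarded, and the least power of the radical contained in $J_2$ is the $(n+2)$-th. If one continued the intersection process for $J_2$ up to the vertex of the cone, one would meet the multiplicity $2^{n+1}$. Our estimate for an arbitrary ideal of quadrics is $\max\{2^n,n+2\}=2^n$.
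\end{exmp}

Three sections follow this introduction. Section 2 collects the facts we need on the intersection process. Section 3 contains the key result, Theorem \ref{ThmLift}, which maps the structure sheaf of each residual scheme to a Koszul complex in the derived category. It leads to Theorem \ref{ThmDiv}, a division theorem on any projective variety that is Cohen-Macaulay along the zeros of the equations.

Section 4 begins with the proof of Theorem \ref{ThmMain}. The same proof removes Jelonek's factor $2$ on arithmetically Cohen-Macaulay varieties and on smooth projective varieties in characteristic zero (Corollary \ref{CorVar}). It also shows that a form vanishing to order $N+n(n-1)$ along $V(J)$ lies in $J$ (Corollary \ref{CorSymb}). For equations of degree $d$, the corresponding order in \cite{EL99} is $(n+1)d^n$.

The second subsection treats membership in a zero-dimensional ideal. Theorem \ref{ThmZeroDim} gives a bound that decreases with the number of solutions and contains the classical theorems of Max Noether and Macaulay. The third subsection gives the examples that prove sharpness. The last two are dedicated to multigraded situations, namely unimodular matrices and sparse systems.

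\medskip

\section{Residual schemes and Vogel cycles}

In Sections 2 and 3, $k$ is algebraically closed and $X$ is an integral projective $k$-scheme of dimension $n\geq 1$. Points are scheme points, and the codimension of $x$ is $\dim\OO_{X,x}$. We say that $X$ is Cohen-Macaulay along a subset if $\OO_{X,x}$ is Cohen-Macaulay for all $x$ in this subset.

A \textsl{section} is a global section of a line bundle on $X$. For a family $f=(f_1,\ldots,f_m)$ with $f_j\in H^0(X,L_j)$, we write $V(f)$ for its scheme of zeros. A section $b$ of $M$ is a \textsl{combination of $f$} if $b=\sum q_jf_j$ with $q_j\in H^0(X,M\otimes L_j^{-1})$.

For an effective cycle $v=\sum \ell_Y[Y]$, set $|v|:=\sum\ell_Y$. A section \textsl{vanishes on $v$} if, at the generic point $y$ of each $Y$, its local equation lies in $\mm_y^{\ell_Y}$. This holds for a product of $|v|$ sections obtained by choosing, for each $Y$, $\ell_Y$ sections that vanish on $Y$. Every section vanishes on the zero cycle.

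\subsection{The B\'ezout inequality}

The following construction is the intersection algorithm of St\"uckrad and Vogel (see \cite{FOV99}).

\begin{defn}
Let $W\subsetneq X$ be closed. A sequence $g=(g_1,\ldots,g_c)$ of sections of line bundles $A_1,\ldots,A_c$ is \textsl{regular off $W$} if each $g_i$ is a non zero-divisor on the scheme $V(g_1,\ldots,g_{i-1})\setminus W$, which may be empty. Its $i$-th \textsl{residual scheme} $X_i$ is the scheme-theoretic closure of $V(g_1,\ldots,g_i)\setminus W$ in $X$. In particular $X_0=X$.
\end{defn}

No associated point of $X_{i-1}$ lies in $W$. Hence $g_i$ is a non zero-divisor on $X_{i-1}$, and $X_i':=X_{i-1}\cap V(g_i)$ is an effective Cartier divisor on $X_{i-1}$. The schemes $X_i\subseteq X_i'$ agree off $W$, so there is an exact sequence
\begin{equation}\label{eqT}
0\to T_i\to \OO_{X_i'}\to\OO_{X_i}\to 0
\end{equation}
with $T_i$ supported in $W$. By induction, all irreducible components of $X_i'$ and of $X_i$ have dimension $n-i$. The $i$-th \textsl{Vogel cycle} is
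\[
v_i:=[X_i']-[X_i]=\sum\ell_Y[Y].
\]
Here $Y$ runs over the components of $X_i'$ contained in $W$, and $\ell_Y$ is the length of $T_i$ at the generic point of $Y$. These generic points are the only points of codimension $i$ in the support of $T_i$.

\begin{lem}\label{lemBezout}
If $c\leq n$ and $A_1,\ldots,A_c,H$ are ample, then
\[
|v_1|+\cdots+|v_c|+H^{n-c}\cdot[X_c]\leq A_1\cdots A_c\cdot H^{n-c}.
\]
\end{lem}

\begin{proof}
By \cite[Lem.\ 1.7.2]{Fu98}, $A_i\cdot[X_{i-1}]$ is the class of $[X_i']=[X_i]+v_i$. Therefore
\[
A_1\cdots A_c\cdot H^{n-c}=\sum_{i=1}^c A_{i+1}\cdots A_c\cdot H^{n-c}\cdot v_i+H^{n-c}\cdot[X_c].
\]
The intersection number of ample line bundles on a subvariety is a positive integer, so the $i$-th term of the sum is at least $|v_i|$.
\end{proof}

\subsection{Choice of a sequence}

\begin{nota}\label{Setting}
Let $L_1,\ldots,L_m,H$ be ample line bundles such that $L_j\otimes L_{j+1}^{-1}$ is globally generated for $j<m$. Let $f_j\in H^0(X,L_j)$ with $f_m\neq 0$, and assume that $X$ is Cohen-Macaulay along $Z:=V(f)$. Let $W\subseteq Z$ be a closed subset such that the scheme $Z\setminus W$ is finite, and let $\delta\geq 0$ be the length of this scheme. Set
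\[
A_1:=L_m,\quad A_i:=L_{i-1}\ \ (2\leq i\leq m),\quad c:=\min\{m,n\},\quad \beta:=A_1\cdots A_c\cdot H^{n-c}.
\]
\end{nota}

Only Theorem \ref{ThmZeroDim} uses the case $W\neq Z$.

\begin{lem}\label{lemChoice}
There are combinations $g_i\in H^0(X,A_i)$ of $f$, for $1\leq i\leq c$, that form a sequence regular off $W$ and satisfy:
\begin{enumerate}
\item $X_c$ is finite, and $X_c\cap Z=Z\setminus W$ as schemes.
\item $|v_1|+\cdots+|v_c|\leq\beta-\delta$.
\item If $W=Z$ and $m>n$, some combination $g_{n+1}\in H^0(X,A_{n+1})$ of $f$ has no zero on $X_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $g_1:=f_m$. For $i\geq 2$ we look for $g_i$ of the form
\[
g_i=f_{i-1}+\sum_{j=i}^{m-1}u_{ij}f_j,\qquad u_{ij}\in H^0(X,L_{i-1}\otimes L_j^{-1}).
\]
Suppose that $g_1,\ldots,g_{i-1}$ are chosen, with $i\leq c$, or with $i=n+1$ in the situation of (3). The substitution is triangular, so $g_1,\ldots,g_{i-1},f_{i-1},\ldots,f_{m-1}$ define $Z$.

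Let $x$ be an associated point of $V(g_1,\ldots,g_{i-1})\setminus W$. We claim that $x\notin Z$. This is clear if $W=Z$. Otherwise $i\leq n$. A point $x$ of $Z\setminus W$ is closed and $\OO_{X,x}$ is Cohen-Macaulay, so $\OO_{X,x}/(g_1,\ldots,g_{i-1})$ has depth $n-i+1>0$. This proves the claim.

It follows that one of $f_{i-1},\ldots,f_{m-1}$ is nonzero at $x$. As the bundles $L_{i-1}\otimes L_j^{-1}$ are globally generated, the tuples $(u_{ij})_j$ with $g_i(x)=0$ form a proper, possibly empty, affine subspace of the space of all tuples. There are finitely many such $x$ and $k$ is infinite, so some $g_i$ is nonzero at all of them. This constructs the sequence and proves (3).

If $c=n$, then $X_c$ is finite. All its points are associated points, so $X_c=V(g)\setminus W$, and (1) follows. The length of $X_c$ is at least $\delta$, and Lemma \ref{lemBezout} gives (2).

If $c=m<n$, then $V(g)=Z$, so $X_c=Z\setminus W$ is finite. Since its components have dimension $n-m>0$, it is empty and $\delta=0$. Again (1) and (2) follow.
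\end{proof}

\medskip

\section{Residual schemes and Koszul complexes}

The sheaf $T_i$ may have embedded points, which the cycle $v_i$ does not see. Koll\'ar controls them through annihilators of local cohomology. This costs a factor $3$ at each stage, and is the reason for his hypothesis on the degrees. The aim of this section is to show that the embedded points cost nothing if one keeps track of a morphism to the Koszul complex.

We work in the derived category $D(X)$ of $\OO_X$-modules. In every tensor product below one factor is a bounded complex of vector bundles, so it is also the derived tensor product.

\begin{nota}
For a family $f$ of sections of $L_1,\ldots,L_m$, let $K(f)=\bigotimes_j[L_j^{-1}\to\OO_X]$ be its Koszul complex, placed in cohomological degrees $-m,\ldots,0$. Its term of degree $-q$ is $\bigoplus_{|I|=q}L_I^{-1}$, where $L_I:=\bigotimes_{j\in I}L_j$. A section $b$ of $M$ is a section of the term of degree $0$ of $K(f)\otimes M$. It therefore defines a class
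\[
[b]_f\in\HH^0(X,K(f)\otimes M)=\Hom_{D(X)}(\OO_X,K(f)\otimes M).
\]
\end{nota}

\subsection{From residual schemes to Koszul complexes}

\begin{lem}\label{lemDepth}
Let $T$ be a coherent sheaf whose support has codimension at least $i$, and assume that $X$ is Cohen-Macaulay along this support. Let $K$ be a complex of vector bundles concentrated in degrees $-i,\ldots,0$. Let $a$ be a section of $M$ that annihilates $T_x$ for every point $x$ of codimension $i$. Then, for any morphism $u:T\to K$ in $D(X)$, the composite
\[
T\xrightarrow{\ u\ }K\xrightarrow{\ a\ }K\otimes M
\]
is zero.
\end{lem}

\begin{proof}
Let $x$ be in the support of $T$ and write $\OO_x=\OO_{X,x}$. The annihilator of $T_x$ has height at least $i$ in a Cohen-Macaulay ring, so it contains a regular sequence $y_1,\ldots,y_i$. By \cite[Lem.\ 1.2.4]{BH98},
\[
\Ext^q_{\OO_x}(T_x,\OO_x)\simeq\Hom_{\OO_x}(T_x,\OO_x/(y_1,\ldots,y_q))\qquad\text{for } 0\leq q\leq i.
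\]
This module is zero for $q<i$. For $q=i$ it embeds in a finite sum of copies of $\OO_x/(y_1,\ldots,y_i)$, which has positive depth when $\dim\OO_x>i$. Hence $\sExt^q(T,\OO_X)=0$ for $q<i$, and every associated point of $\sExt^i(T,\OO_X)$ has codimension $i$.

Consider the spectral sequence $E_1^{p,q}=\sExt^q(T,K^p)\Rightarrow\sExt^{p+q}(T,K)$. Its nonzero terms have $p\geq -i$ and $q\geq i$. It follows that $\sExt^j(T,K)=0$ for $j<0$, and that
\[
\EE:=\sExt^0(T,K)\subseteq\sExt^i(T,K^{-i}).
\]
By the first fact, the local-to-global spectral sequence gives $\Hom_{D(X)}(T,K)=H^0(X,\EE)$. Likewise $\Hom_{D(X)}(T,K\otimes M)=H^0(X,\EE\otimes M)$, and the composite corresponds to the section $au$.

By the second fact, an associated point $x$ of $\EE$ has codimension $i$, and $\EE_x$ is annihilated by the annihilator of $T_x$. Thus the germ of $au$ is zero at every associated point of $\EE\otimes M$, and $au=0$.
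\end{proof}

\begin{thm}\label{ThmLift}
Assume that $X$ is Cohen-Macaulay along $W$, and let $g=(g_1,\ldots,g_c)$ be regular off $W$. For each $i$, let $a_i$ be a section of a line bundle $M_i$ that vanishes on $v_i$. Set $a:=a_1\cdots a_c$ and $M:=M_1\otimes\cdots\otimes M_c$. Then $[a]_g$ factors in $D(X)$ as
\[
\OO_X\xrightarrow{\ \pi\ }\OO_{X_c}\xrightarrow{\ \phi\ }K(g)\otimes M,
\]
where $\pi$ is the restriction map.
\end{thm}

\begin{proof}
We induct on $c$, the case $c=0$ being trivial. Let $g'$, $a'$, $M'$, $\pi'$ and $\phi'$ be the objects corresponding to $c-1$, so that $\phi'\pi'=[a']_{g'}$. Let $\iota:\OO_X\to K(g_c)$ be the inclusion of the term of degree $0$.

Since $g_c$ is a non zero-divisor on $X_{c-1}$, the natural map $\epsilon:\OO_{X_{c-1}}\otimes K(g_c)\to\OO_{X_c'}$ is a quasi-isomorphism. Using $K(g)=K(g')\otimes K(g_c)$, define
\[
\psi:=(\phi'\otimes 1)\circ\epsilon^{-1}:\OO_{X_c'}\longrightarrow K(g)\otimes M'.
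\]
The restriction map $\OO_X\to\OO_{X_c'}$ equals $\epsilon\circ(\pi'\otimes\iota)$. Its composite with $\psi$ is therefore $[a']_{g'}\otimes\iota=[a']_g$.

The section $a_c$ annihilates the stalks of $T_c$ in codimension $c$, because a module of length $\ell$ over a local ring is annihilated by the $\ell$-th power of the maximal ideal. By Lemma \ref{lemDepth}, the restriction of $a_c\psi$ to $T_c$ is zero. Applying $\Hom_{D(X)}(-,K(g)\otimes M)$ to the triangle given by \eqref{eqT}, we see that $a_c\psi$ factors through a morphism $\phi:\OO_{X_c}\to K(g)\otimes M$. It satisfies $\phi\pi=a_c[a']_g=[a]_g$.
\end{proof}

Once the residual scheme is finite, the remaining equations can be used all at once.

\begin{cor}\label{CorClass}
In the situation of Theorem \ref{ThmLift}, assume that $X_c$ is finite. Let $f$ be a finite family of sections such that every $g_i$ is a combination of $f$. If a section $h$ of a line bundle $M_0$ restricts to zero on the scheme $X_c\cap V(f)$, then $[ah]_f=0$.
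\end{cor}

\begin{proof}
Let $f_j\in H^0(X,L_j)$. The expressions of the $g_i$, together with the identity, give a map $\bigoplus A_i^{-1}\oplus\bigoplus L_j^{-1}\to\bigoplus L_j^{-1}$ that commutes with the maps to $\OO_X$. Its exterior powers form a morphism of complexes $\kappa:K(g)\otimes K(f)\to K(f)$, which is the identity in degree $0$. Denoting its twist by the same letter, we get
\[
[ah]_f=\kappa\circ([a]_g\otimes[h]_f)=\kappa\circ(\phi\otimes 1)\circ(\pi\otimes[h]_f).
\]
The morphism $\pi\otimes[h]_f$ is an element of $\HH^0(X,\OO_{X_c}\otimes K(f)\otimes M_0)$. The terms of this complex have finite support, hence no higher cohomology. So this group is $H^0(X,\OO_{X_c\cap V(f)}\otimes M_0)$, and the element is the restriction of $h$, which is zero.
\end{proof}

\begin{rem}
Sombra \cite[\S 1]{So99}, following Dub\'e, also disposes of embedded components by an unmixedness argument. He applies it to an auxiliary complete intersection of higher degree, whereas Lemma \ref{lemDepth} applies to the Koszul complex itself, exact or not. Proving a containment of ideals through the vanishing of a map in the derived category is also the strategy of \cite{MMRS} for the Brian\c con-Skoda theorem.
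\end{rem}

\subsection{From Koszul complexes to ideal membership}

\begin{lem}\label{lemMember}
Let $f$ be a family of sections of $L_1,\ldots,L_m$, and let $b$ be a section of $M$ with $[b]_f=0$. Assume that $H^p(X,M\otimes L_I^{-1})=0$ whenever $p\geq 1$ and $|I|=p+1$. Then $b$ is a combination of $f$.
\end{lem}

\begin{proof}
The \v Cech-Koszul double complex gives a spectral sequence
\[
E_1^{-q,p}=\bigoplus_{|I|=q}H^p(X,M\otimes L_I^{-1})\Rightarrow\HH^{p-q}(X,K(f)\otimes M).
\]
The term $E_2^{0,0}$ is the quotient of $H^0(X,M)$ by the combinations of $f$. No nonzero differential leaves this position. For $p\geq 1$, the differential that reaches it on page $p+1$ starts from a subquotient of $E_1^{-p-1,p}=0$. Hence $E_2^{0,0}=E_\infty^{0,0}$, and the edge map $b\mapsto[b]_f$ is injective on $E_2^{0,0}$.
\end{proof}

\begin{rem}
Let $X$ be a smooth toric variety with Cox ring $S$ and irrelevant ideal $B$. The hypothesis then says that, for each $i$, the degree of $b$ avoids the support of $H^i_B(S)$ shifted by the sums of $i$ of the degrees of the $f_j$. When $V(f)$ is empty, every class $[b]_f$ is zero, and the lemma is a case of the estimate of Botbol and Chardin for the support of Koszul homology \cite[\S 3.1]{BC17}. The proof above is the same spectral sequence argument. Corollary \ref{CorClass} is what makes it usable when $V(f)$ is not empty.
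\end{rem}

Combining the two steps one obtains:

\begin{thm}\label{ThmDiv}
With Notation \ref{Setting}, there are effective cycles $v_1,\ldots,v_c$ supported in $W$, with
\[
|v_1|+\cdots+|v_c|\leq\beta-\delta,
\]
that have the following property. Let $a_i$ be a section vanishing on $v_i$, for $1\leq i\leq c$, and let $h$ be a section that restricts to zero on the scheme $Z\setminus W$. Let $M$ be the line bundle of which $b:=ha_1\cdots a_c$ is a section. If
\begin{equation}\label{eqVan}
H^p(X,M\otimes A_I^{-1})=0\quad\text{for all } p\geq 1 \text{ and all } I\subseteq\{1,\ldots,m\}\text{ with }|I|=p+1,
\end{equation}
then $b$ is a combination of $f$. When $W=Z$, it suffices to have \eqref{eqVan} for the subsets $I$ of $\{1,\ldots,\min\{m,n+1\}\}$.
\end{thm}

\begin{proof}
Take the Vogel cycles of the sequence given by Lemma \ref{lemChoice}. Corollary \ref{CorClass} shows that $[b]_f=0$. The $A_i$ are a permutation of the $L_j$, so Lemma \ref{lemMember} applies.

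If $W=Z$ and $m>n$, apply Corollary \ref{CorClass} and Lemma \ref{lemMember} to the family $(g_1,\ldots,g_{n+1})$ in place of $f$. This family has no common zero on $X_n$, and its combinations are combinations of $f$.
\end{proof}

\medskip

\section{The effective Nullstellensatz}

In this section we apply Theorem \ref{ThmDiv} on varieties whose cohomology is under control. For integers $n\geq 1$ and $d_1\geq\cdots\geq d_m\geq 1$, set $e_1:=d_m$ and $e_i:=d_{i-1}$ for $2\leq i\leq m$. With $c=\min\{m,n\}$, the number \eqref{eqN} and the Macaulay bound are
\[
N=e_1\cdots e_c\qquad\text{and}\qquad\mu:=1+\sum_{i=1}^{\min\{m,n+1\}}(e_i-1).
\]

\begin{lem}\label{lemNum}
If $n\geq 2$ and $d_m\geq 2$, then $\mu\leq N$.
\end{lem}

\begin{proof}
Write $u_i=e_i-1$ and expand $N=\prod_{i\leq c}(1+u_i)$. This gives $N\geq 1+u_1+\cdots+u_c$, which settles the case $m\leq n$. If $m>n$, the expansion also contains the term
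\[
u_1u_2=(d_m-1)(d_1-1)\geq d_n-1=u_{n+1}.\qedhere
\]
\end{proof}

\subsection{Homogeneous ideals and Koll\'ar's bound}

For a standard graded algebra $R$ with irrelevant ideal $\mm$, recall that $\reg(R)=\max\{i+j\ \vert\ H^i_\mm(R)_j\neq 0\}$.

\begin{thm}\label{ThmHom}
Let $k$ be algebraically closed, and let $R$ be the homogeneous coordinate ring of an integral closed subscheme $X\subseteq\PP^s$ of dimension $n\geq 1$. Let $J\subset R$ be generated by nonzero forms of degrees $d_1\geq\cdots\geq d_m\geq 1$, and assume that $X$ is Cohen-Macaulay along $V(J)$.

Then there are effective cycles $v_1,\ldots,v_c$ supported in $V(J)$, with $\sum|v_i|\leq N\deg X$, such that the ideals $\qq_i$ generated by the forms vanishing on $v_i$ satisfy
\[
(\qq_1\cdots\qq_c)_\nu\subseteq J\qquad\text{for all }\nu\geq\mu+\reg(R).
\]
In particular, $(\sqrt J)^\nu\subseteq J$ for $\nu=\max\{N\deg X,\ \mu+\reg(R)\}$.
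\end{thm}

\begin{proof}
Apply Theorem \ref{ThmDiv} with $L_j=\OO_X(d_j)$, $H=\OO_X(1)$, $W=Z$ and $h=1$. Then $\beta=N\deg X$. The space $(\qq_1\cdots\qq_c)_\nu$ is spanned by products $b=a_1\cdots a_c$ of forms $a_i$ vanishing on $v_i$.

Let $p\geq 1$, let $I\subseteq\{1,\ldots,\min\{m,n+1\}\}$ have $p+1$ elements, and set $e_I:=\sum_{i\in I}e_i$. One has $\mu\geq e_I-p$, so that $(\nu-e_I)+(p+1)>\reg(R)$. Hence
\[
H^p(X,\OO_X(\nu-e_I))=H^{p+1}_\mm(R)_{\nu-e_I}=0.
\]
Thus $b$ is a combination of the generators of $J$, with coefficients in $H^0(X,\OO_X(\nu-d_j))$. Since $\mu\geq d_1$, we have $\nu-d_j\geq\reg(R)$ and $H^1_\mm(R)_{\nu-d_j}=0$. So these coefficients come from $R$. As $R_\nu$ injects in $H^0(X,\OO_X(\nu))$, we get $b\in J$.

For the last assertion, notice that $(\sqrt J)^{|v_i|}\subseteq\qq_i$ and that $(\sqrt J)^\nu\subseteq\mm^\nu$.
\end{proof}

Conditions of the same shape, an order of vanishing together with a degree at least the Macaulay bound, appear in \cite[Introduction, Example 1]{EL99} and in \cite{Hi01}. There the order of vanishing carries a factor that comes from Skoda's theorem.

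\begin{proof}[Proof of Theorem \ref{ThmMain}]
Membership in an ideal can be tested after a field extension, so we may assume that $k=\bar k$ in (1). Take $X=\PP^n$ in Theorem \ref{ThmHom}. Then $\deg X=1$ and $\reg(R)=0$, and Lemma \ref{lemNum} gives (1).

For (2), let $J$ be generated by the homogenizations of the $f_i$. Then $x_0\in\sqrt J$, so $x_0^N\in J$ by (1). Setting $x_0=1$ gives the identity. Sharpness is shown in Example \ref{exSharp}.
\end{proof}

On a variety of degree $D$ and for $m>n$, Jelonek's bound for the B\'ezout identity is $2DN-1$ \cite{Je05}. The next result halves it, whatever the degrees $d_i\geq 2$, for two large classes of varieties.

\begin{cor}\label{CorVar}
In Theorem \ref{ThmHom}, assume that $m>n\geq 2$ and $d_m\geq 2$. Assume also that $R$ is Cohen-Macaulay, or that $X$ is smooth and $k$ has characteristic zero. Then
\[
(\sqrt J)^{N\deg X}\subseteq J.
\]
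In particular, if $V(J)\subseteq V(x_0)$, there is a B\'ezout identity of degree at most $N\deg X$ on the affine variety $X\setminus V(x_0)$.
\end{cor}

\begin{proof}
Set $D:=\deg X$. If $R$ is Cohen-Macaulay, which includes the case $D=1$, a linear Artinian reduction of $R$ has length $D$, so $\reg(R)\leq D-1$. If $X$ is smooth in characteristic zero and $D\geq 2$, Mumford's bound \cite[Thm.\ 3.12]{BM93} says that $\reg(R)+1\leq(n+1)(D-2)+2$.

In both cases $\reg(R)\leq(n+1)(D-1)$. Since $N\geq 2^n\geq n+1$, Lemma \ref{lemNum} gives $\mu+\reg(R)\leq N+N(D-1)=ND$.
\end{proof}

The ideals $\qq_i$ are defined by orders of vanishing, and there are at most $n$ of them. This allows one to pass to symbolic powers at a small cost.

\begin{cor}\label{CorSymb}
Let $J$ be as in Theorem \ref{ThmMain}(1), with $k$ algebraically closed. Then the symbolic power $(\sqrt J)^{(N+c(c-1))}$ is contained in $J$.
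\end{cor}

\begin{proof}
Set $I:=\sqrt J$. If $I=\mm$ this follows from Theorem \ref{ThmMain}. Otherwise the minimal primes of $I$ have height at most $c$. For such a radical ideal in a regular ring containing a field, Johnson \cite{Jo14} (see also \cite{Mu22}) proved that
\[
I^{(t_1+\cdots+t_r+r(c-1))}\subseteq I^{(t_1)}\cdots I^{(t_r)}\qquad\text{for all } t_1,\ldots,t_r\geq 1.
\]
By the Zariski-Nagata theorem \cite[(38.3)]{Na62}, $\pp^{(t)}\subseteq(\pp')^{(t)}$ for primes $\pp\subseteq\pp'$ of a regular ring. Hence $I^{(|v_i|)}\subseteq\qq_i$, and $I^{(t)}\subseteq\mm^t$ for all $t$. Taking for the $t_j$ the nonzero numbers $|v_i|$, we obtain
\[
I^{(N+c(c-1))}\subseteq(\qq_1\cdots\qq_c)\cap\mm^N,
\]
which lies in $J$ by Theorem \ref{ThmHom} and Lemma \ref{lemNum}.
\end{proof}

We do not know whether the additive term is needed, so the following case of the question of Ein and Lazarsfeld is not settled here.

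\begin{ques}
Does $(\sqrt J)^{(N)}\subseteq J$ hold under the hypotheses of Theorem \ref{ThmMain}(1)?
\end{ques}

\subsection{Zero-dimensional ideals}

Singly exponential bounds for membership in a zero-dimensional ideal go back to \cite{DFGS91}. In our approach the solutions at finite distance are simply kept in the residual scheme, and each of them lowers the bound by one.

\begin{thm}\label{ThmZeroDim}
Let $k$ be a field, and let $I\subseteq k[x_1,\ldots,x_n]$ be generated by polynomials $f_1,\ldots,f_m$ of degrees $d_1\geq\cdots\geq d_m\geq 1$. Assume that $\delta:=\dim_kk[x_1,\ldots,x_n]/I$ is finite. Then any nonzero $h\in I$ can be written as $h=\sum q_if_i$ with $\deg(q_if_i)\leq\nu$, where
\[
\nu:=\begin{cases}\deg h+N-\delta&\text{if } m\leq n,\\ \max\{\deg h+N-\delta,\ d_1+\cdots+d_{n+1}-n\}&\text{if } m>n.\end{cases}
\]
\end{thm}

\begin{proof}
The assertion is the solvability of a linear system over $k$, so we may assume that $k=\bar k$. Apply Theorem \ref{ThmDiv} on $\PP^n$ to the homogenizations of the $f_i$, with $H=\OO(1)$ and $W=Z\cap V(x_0)$. The scheme $Z\setminus W$ is the one defined by $I$, so $t:=\sum|v_i|\leq N-\delta$.

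The form $x_0^{|v_i|}$ vanishes on $v_i$. If $\tilde h$ is the homogenization of $h$, the form $x_0^{\nu-\deg h-t}\tilde h$ restricts to zero on $Z\setminus W$. The product of all these forms is $b=x_0^{\nu-\deg h}\tilde h$, of degree $\nu$.

On $\PP^n$, condition \eqref{eqVan} can only fail for $p=n$. It is therefore automatic if $m\leq n$. If $m>n$, it holds because $\nu-(d_1+\cdots+d_{n+1})\geq -n$. Setting $x_0=1$ in the resulting expression of $b$ concludes the proof.
\end{proof}

Notice that for $m=n$ and no zeros at infinity one has $\delta=N$, and this is Max Noether's theorem. For $m>n$ and no zeros at infinity one has $t=0$ in the proof, which then works for $\nu=\max\{\deg h,\ d_1+\cdots+d_{n+1}-n\}$. For $h=1$ this is Macaulay's theorem.

\subsection{Examples: the bounds are attained}

\begin{exmp}\label{exSharp}
We recall the example of Masser, Philippon, Lazard and Mora, in the form used in \cite{Ko88}. Let $m,n\geq 2$, and let $J$ be generated by
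\begin{gather*}
F_1=x_1^{e_1},\qquad F_i=x_{i-1}x_c^{e_i-1}-x_i^{e_i}\quad(1<i<c),\\
F_c=x_{c-1}x_c^{e_c-1}-x_0^{e_c},\qquad F_i=x_1^{e_i}\quad(c<i\leq m).
\end{gather*}
One sees successively that $x_1,\ldots,x_{c-1},x_0\in\sqrt J$. Substitute $x_0=t$, $x_i=t^{e_{i+1}\cdots e_c}$ for $1\leq i<c$, and $x_i=1$ for $i\geq c$. Then $F_2,\ldots,F_c$ become zero. The other generators become multiples of $t^N$, because $e_i\geq e_1$. Hence $x_0^{N-1}\notin J$.

The polynomials $F_i(1,x_1,\ldots,x_n)$ have degrees $e_i$ and no common zero. A B\'ezout identity of degree at most $N-1$ for them would give $x_0^{N-1}\in J$. This proves the last assertion of Theorem \ref{ThmMain}.
\end{exmp}

\begin{exmp}
Let $d\geq 2$ and $1\leq\delta\leq d$. In $k[x,y]$ take $f_1=x^d-x^{d-\delta}$, $f_2=xy-1$ and $h=y^\delta-1$. The quotient by $(f_1,f_2)$ has dimension $\delta$, and Theorem \ref{ThmZeroDim} gives $\nu=\delta+2d-\delta=2d$. In any expression $h=q_1f_1+q_2f_2$ one has $q_1\equiv -y^d$ modulo $f_2$. Hence $\deg(q_1f_1)\geq 2d$, and the bound is attained.
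\end{exmp}

\subsection{Unimodular matrices}

A right inverse of an $r\times m$ unimodular matrix with entries of degree $d$ can be obtained from a B\'ezout identity for its maximal minors. This gives a bound of order $r^nd^n$. Working on a product of projective spaces replaces $r^n$ by a binomial coefficient, which is about $r^n/n!$ for large $r$.

\begin{thm}
Let $k$ be a field and $n,d\geq 1$. Let $\Phi$ be an $r\times m$ matrix with entries of degree at most $d$ in $k[x_1,\ldots,x_n]$, which has rank $r$ at every point of $\bar k^n$. Then $\Phi$ has a right inverse with entries of degree at most $\nu-d$, where
\[
\nu:=\max\left\{\binom{n+r-1}{n}d^n,\ (n+r)d-n\right\}.
\]
\end{thm}

\begin{proof}
We may assume that $k=\bar k$ and that no column is zero. Let $X=\PP^n\times\PP^{r-1}$, with coordinates $y_1,\ldots,y_r$ on the second factor, and let $L=\OO(d,1)$. Homogenize the entries to forms $\tilde\Phi_{ij}$ of degree $d$, and set $f_j:=\sum_i y_i\tilde\Phi_{ij}\in H^0(X,L)$. The hypothesis on the rank says that $Z\subseteq V(x_0)$.

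Apply Theorem \ref{ThmDiv} with $L_j=H=L$ and $W=Z$. Then $\beta=\binom{n+r-1}{n}d^n\leq\nu$, so $b=x_0^\nu y_l$ has the required form for every $l$. Condition \eqref{eqVan} asks that
\[
H^p(X,\OO(\nu-(p+1)d,-p))=0\qquad\text{for } p\geq 1.
\]
If $r\geq 2$, the sheaf $\OO(-p)$ on $\PP^{r-1}$ has cohomology only in degree $r-1$, and only when $p\geq r$. By the K\"unneth formula, only $p=n+r-1$ remains to be checked, and the same is true if $r=1$. For this $p$ the group is zero because $\nu-(n+r)d\geq -n$.

Thus $x_0^\nu y_l=\sum_jf_jQ_{jl}$, where the $Q_{jl}$ are forms of degree $\nu-d$ in $x_0,\ldots,x_n$. Setting $x_0=1$ in the matrix $(Q_{jl})$ gives a right inverse.
\end{proof}

\subsection{Sparse systems}

Let $P\subset\RR^n$ be a lattice polytope of dimension $n$, and let $\Vol(P)$ be $n!$ times its volume. We use the following facts from \cite[Chap.\ 6, 9 and 13]{CLS11}. The toric variety $X_P$ is projective and Cohen-Macaulay. Any lattice polytope $Q$ whose normal fan is refined by that of $P$ defines a globally generated line bundle $L_Q$ on $X_P$. This bundle has no higher cohomology, and its sections are the Laurent polynomials supported in $Q$. One has $L_{Q+Q'}=L_Q\otimes L_{Q'}$. Finally $L_P$ is ample, with top self-intersection $\Vol(P)$. We write $\Delta$ for the standard simplex.

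\begin{thm}\label{ThmSparse}
Let $P$ and $Q$ be lattice polytopes of dimension $n$ such that the normal fan of $P$ refines that of $Q$, and set $V:=\Vol(P)$. Let $f_1,\ldots,f_m$ be Laurent polynomials over a field $k$, supported in $P$.
\begin{enumerate}
\item If the $f_i$ have no common zero in $(\bar k^*)^n$, then some monomial equals $\sum q_if_i$ with the $q_i$ supported in $nP+VQ$. The same holds with $\max\{V-1,n\}P$ in place of $nP+VQ$.
\item Assume that $0\in P\subset\RR^n_{\geq 0}$ and $\Delta\subseteq Q\subset\RR^n_{\geq 0}$. If the $f_i$ have no common zero in $\bar k^n$, then $1=\sum q_if_i$ with the $q_i$ supported in $nP+VQ$.
\end{enumerate}
\end{thm}

\begin{proof}
Once the monomial is fixed, the assertions are linear systems over $k$. So we may assume that $k=\bar k$, and that no $f_i$ is zero. Apply Theorem \ref{ThmDiv} on $X_P$ with $L_j=H=L_P$ and $W=Z$. Then $t:=\sum|v_i|\leq V$.

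Let $M$ be the line bundle of $(n+1)P+VQ$. For $p\leq n$, the bundle $M\otimes L_P^{-p-1}$ is that of $(n-p)P+VQ$, and cohomology vanishes in degrees $p>n$. Hence \eqref{eqVan} holds.

For (1), each component of $v_i$ lies in a torus-invariant prime divisor. Let $\rho$ be the corresponding primitive inner normal vector of $P$. The section $x^u$ of $L_Q$ vanishes on this divisor to order $\langle u,\rho\rangle-\min_Q\langle\,\cdot\,,\rho\rangle$. As $Q$ has dimension $n$, this order is positive for some vertex $u$. We can therefore choose the $a_i$ so that $a_1\cdots a_c$ is a monomial section of $L_{tQ}$. Take for $h$ any monomial section of $L_{(n+1)P+(V-t)Q}$. Then $b$ is a monomial, and Theorem \ref{ThmDiv} gives the first claim. For the second, set $\nu:=\max\{V,n+1\}$ and argue in the same way with $Q=P$, $M=L_{\nu P}$ and $h$ a monomial section of $L_{(\nu-t)P}$.

For (2), let $\sigma$ be the monomial $1$, seen as a section of $L_Q$. Let $z$ be a closed point with $\sigma(z)\neq 0$. Since $\Delta\subseteq Q$, the functions $x_1,\ldots,x_n$ are regular at $z$, and so are all the monomials with exponent in $P$. As these monomials generate $L_P$, the section $1$ of $L_P$ generates it at $z$. Thus the section $f_i$ vanishes at $z$ only if the polynomial $f_i$ vanishes at $(x_1(z),\ldots,x_n(z))$. It follows that $Z\subseteq V(\sigma)$. We may then take $a_i=\sigma^{|v_i|}$, and for $h$ the section $1$ of $L_{(n+1)P+(V-t)Q}$, so that $b=1$.
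\end{proof}

In the Laurent case, the dilation factor of $P$ in \cite[Thm.\ 2]{So99} is $n^{2n+3}V^2$. In the polynomial case, the degree bounds of \cite{So99} and \cite{HJS} contain the product of a volume or mixed volume by the degree of the equations. If $P\subseteq d\Delta$, Theorem \ref{ThmSparse}(2) with $Q=\Delta$ gives instead
\[
\deg q_i\leq\Vol(P)+nd.
\]
For $P=d\Delta$ this has the correct leading term $d^n$. The condition on the normal fans can always be met by replacing $P$ with $P+\Delta$ and $d$ with $d+1$.

\end{document}
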